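# The Online Grid Update Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Online Grid Update, a pairwise analogue of list update on the $d$-dimensional grid. An algorithm keeps $n$ elements on the $n$ nodes of the grid. Pairs of elements are requested online, and a request costs the distance between its two elements. Swapping two neighboring elements costs one. Avin, van Duijn and Schmid proved a lower bound of $\Omega(\log n)$ on the competitive ratio, and never moving gives an upper bound of $O(n^{1/d})$.

We show that the competitive ratio is polylogarithmic in every fixed dimension. Our algorithm is deterministic, uses no spare nodes, and competes with the dynamic optimum. It builds on the lazy rounding approach that Fotakis, Kavouras, Koumoutsos, Skoulakis and Vardas developed for Online Min-Sum Set Cover.

The rounding step also gives a geometric result. Every set of $N^d$ points of $\mathbb Z^d$ has a bijection onto $\{1,\dots,N\}^d$ whose Lipschitz constant is polylogarithmic in $N$. Feige had asked whether a constant suffices, which is known to be false.

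## 1 Introduction

In the $d$-dimensional arrangement problem, we are given a set $U$ of $n=N^d$ elements and a collection of pairs from $U$. A *layout* is a bijection $\pi$ from $U$ to the grid $\{1,\dots,N\}^d$. A pair $\{u,v\}$ costs the $\ell_1$ distance $|\pi(u)-\pi(v)|$, and the goal is a layout of minimum total cost. For $d=1$ this is Minimum Linear Arrangement.

**Online Grid Update.** In the online version, a pair $\{u_t,v_t\}$ of distinct elements arrives at each time $t$. The algorithm pays an *access cost* equal to their distance in its current layout. It may then swap elements on adjacent nodes, at a *moving cost* of one per swap. Avin, van Duijn and Schmid [ADS19] introduced this problem under the name Distributed Grid Update.

**Motivation.** Consider processes running on a mesh of machines. A message uses one link per hop, and processes can migrate to get closer to their partners. The communication pattern is unknown and changes over time, so the system must decide when a migration is worth its price.

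**Benchmarks.** We compare against the *dynamic* optimum, which knows all requests and may also rearrange its layout. An algorithm is $c$-competitive if its cost is at most $c$ times the optimal cost, plus a term that depends only on $n$ and $d$.

**Previous Work on Lines and Grids.** Every request costs between $1$ and $dN$, so never moving is $O(n^{1/d})$-competitive. The deterministic competitive ratio is $\Omega(\log n)$, both on lines and on grids [ADS19]. For $d\ge2$ and unrestricted requests, we know of no upper bound better than the trivial one, even with randomization.

The case $d=1$ is the dynamic minimum linear arrangement problem of Olver et al. [OPS+18], who proved an $\Omega(\log n)$ lower bound for randomized algorithms. It has an offline $O(\log n\log\log n)$-approximation [BE24]. Online algorithms for restricted request graphs and for a learning variant appear in [ADS19, APSS22, DPB+24].

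### 1.1 Our Results

Our main result determines the competitive ratio up to the exponent of the logarithm.

**Theorem 1.1.** *For every fixed $d\ge1$, Online Grid Update has a deterministic online algorithm with competitive ratio $(\log n)^{O(d^2)}$.*

The starting point is the method of Fotakis et al. [FKK+20]. They maintain a distribution over permutations and round it to a single permutation that, for *every* possible request, costs little more than the distribution does. They round again only when the distribution has changed enough to pay for the move.

Their distribution comes from multiplicative weights and competes with a static solution. Each new rounding may rearrange the whole permutation. A dynamic adversary can invalidate a layout by moving a single element, so we need a version of the method that is lazy separately at every location and every scale.

We split the task in two. A *fractional layout* is a map $p$ from $U$ to a normed space such that

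$$\sum_{v\in S}\|p(u)-p(v)\|\ \ge\ \tfrac16|S|^{1+1/d}\qquad\text{for all }u\in U,\ S\subseteq U\setminus\{u\}.\tag{1}$$

For two maps $p,p'$ from $U$ to a metric space, let $\operatorname{disp}(p,p')$ be the sum over $u$ of the distance between $p(u)$ and $p'(u)$. A *phase* is a sequence $\sigma$ of $T=n^3$ requests. The cost of $p_1,\dots,p_T$ on $\sigma$ is

$$\sum_{t=1}^T\|p_t(u_t)-p_t(v_t)\|+\sum_{t=2}^T\operatorname{disp}(p_{t-1},p_t).$$

Let $\operatorname{OPT}(\sigma)$ be the minimum of this cost over sequences of true layouts. Note that $\operatorname{OPT}(\sigma)\ge n^3$.

**Theorem 1.2.** *There is a deterministic algorithm that, on every phase $\sigma$, produces fractional layouts $p_1,\dots,p_T$ of cost $O(\log^{12}n)\operatorname{OPT}(\sigma)$. The maps take values in one fixed $\ell_1$ space, and $p_t$ depends only on the first $t$ requests.*

**Theorem 1.3.** *There is a deterministic online algorithm that turns fractional layouts $p_1,p_2,\dots$ in any fixed normed space into layouts $\pi_1,\pi_2,\dots$ such that*

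$$|\pi_t(u)-\pi_t(v)|\le O(\log^{2d+25}n)\,\|p_t(u)-p_t(v)\|\qquad\text{for all }t,u,v,$$

$$\sum_{t\ge2}\operatorname{disp}(\pi_{t-1},\pi_t)\le(\log n)^{O(d^2)}\Big(n+\sum_{t\ge2}\operatorname{disp}(p_{t-1},p_t)\Big).$$

As in [FKK+20], the resulting algorithm is not computationally efficient. We have not optimized the exponents.

**Mapping Point Sets onto the Grid.** Feige asked whether every set of $N^2$ points of $\mathbb Z^2$ has an $O(1)$-Lipschitz bijection onto the $N\times N$ grid. Dymond, Kaluža and Kopecká [DKK18] showed that the answer is no in every dimension $d\ge2$. Dymond [Dym20] proved a logarithmic bound for random sets and noted that no nontrivial bound was known in the worst case. We are not aware of a later one. Every $n$-point subset of $\mathbb Z^d$ satisfies (1), so Theorem 1.3 for a single time step gives the following.

**Corollary 1.4.** *Every set of $N^d$ points of $\mathbb Z^d$, with $N\ge2$, has a bijection onto $\{1,\dots,N\}^d$ with Lipschitz constant $O(\log^{2d+25}N)$.*

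### 1.2 Further Related Work

**Other Host Networks.** The same problem has been studied on stars [DMPS26] and on clusters of bounded capacity [ABL+20]. For clusters, the deterministic competitive ratio is at least linear in the cluster size, even with extra capacity. Theorem 1.1 shows that grids have no such obstacle.

**Offline Layouts.** Constraints like (1) are the spreading constraints of Even et al. [ENRS00]. Feige [Fei00] used random Lipschitz maps of low density to approximate bandwidth, and Vempala [Vem98] extended this to grids. Our rounding also uses random Lipschitz maps. In addition, it must fill the grid exactly and change slowly against an adaptive adversary.

**Borrowed Tools.** Kesselheim et al. [KMPS26] developed the method of following the posterior of the offline optimum and then applying the minimax theorem. Our sketch of the posterior combines distance coordinates in the style of Bourgain [Bou85] with the random shifts of Miller, Peng and Xu [MPX13]. Lemma 2.4 is an instance of a principle of Crandall and Tartar [CT80].

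Rebuilding windows at all scales comes from list labeling [IKR81]. The heat flow map of Section 3.2 is that of Kim and Milman [KM12], and Burago and Kleiner [BK02] earlier rectified point sets of nearly uniform density. Section 3.3 uses a theorem of Schild, Rao and Srivastava [SRS18].

### 1.3 Preliminaries

**Notation.** Constants in $O(\cdot)$ may depend on $d$, except in exponents. We assume that $n$ exceeds a constant depending on $d$, since otherwise all claims are trivial. Let $\lambda$ be the least power of two above $C\ln n$, where $C$ is a large absolute constant. The notation $\tilde O(\cdot)$ hides a factor $\lambda^{O(d^2)}$.

**Swaps.** The number of swaps needed to turn $\pi$ into $\pi'$ lies between $\frac12\operatorname{disp}(\pi,\pi')$ and $2\operatorname{disp}(\pi,\pi')$. The lower bound holds because a swap moves two elements by one step. For the upper bound, write each cycle of the rearrangement as a product of exchanges of its consecutive nodes. Exchanging the contents of two nodes at distance $k$ takes $2k-1$ swaps.

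**Fractional Layouts.** In $\mathbb Z^d$, the $k$-th nearest other point to a given point is at distance at least $k^{1/d}/3$. Summing over $k$ shows that every injection into $\mathbb Z^d$ satisfies (1). Conversely, (1) implies that all distances are at least $1/6$. It also implies that at most $(6R)^d$ other elements lie within distance $R$ of any element.

**Gumbel Variables.** A standard Gumbel variable $G$ has distribution function $\exp(-e^{-x})$. Its density is at most $1/e$, and $\Pr[|G|>\lambda]\le2e^{-\lambda}$. Let $G_c$ be independent copies and let $w_c$ be real numbers. Then $\max_c(G_c+w_c)-\ln\sum_ce^{w_c}$ is again standard Gumbel. The largest of the values $G_c+w_c$ exceeds all others by more than $x\ge0$ with probability

$$\sum_c\frac{e^{w_c}}{e^{w_c}+e^x\sum_{c'\ne c}e^{w_{c'}}}\ \ge\ e^{-x}.\tag{2}$$

## 2 A Competitive Fractional Algorithm

This section proves Theorem 1.2 in three steps.

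1. We assume that the phase is drawn from a known distribution. The posterior of the optimal solution then defines a metric, which we summarize by $O(\lambda^2)$ coordinates (Section 2.1).
2. These coordinates may fluctuate too much to be followed exactly. We track them lazily (Section 2.2) and replace them by slowly moving ones (Section 2.3).
3. We remove the distribution by a minimax argument (Section 2.4).

### 2.1 Using the Posterior Distribution

Fix a distribution over phases, and for each phase fix an optimal solution $\pi^*_1,\dots,\pi^*_T$. Let $B=\mathbb E[\operatorname{OPT}(\sigma)]\ge n^3$, and let $\mathcal F_t$ be the information in the first $t$ requests.

A *point* is a pair $u^t=(u,t)\in U\times\{1,\dots,T\}$. Its position is the random node $\pi^*_t(u)$. For points $x,y$, let $D_t(x,y)$ be the expected distance between their positions given $\mathcal F_t$. Each $D_t$ is a pseudometric on $n^4$ points, and $D_t(x,y)$ is a martingale in $t$.

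For elements, write $D_t(u,v)=D_t(u^t,v^t)$. This is an average of layout metrics. It therefore satisfies (1), and $1\le D_t(u,v)\le dn$ for $u\ne v$. The quantities $m_t(u)=D_{t-1}(u^{t-1},u^t)$ satisfy $\sum_{t\ge2}\sum_u\mathbb E[m_t(u)]\le B$.

**The Sketch.** The *scales* are the powers of two in $[1/n,n^2]$. For each scale $r$ we take $\lambda$ indices $j$ with $r_j=r$, for $O(\lambda^2)$ indices in total. Given shifts $G_{j,c}$ for all indices $j$ and points $c$, define

$$f_{j,t}(x)=\max_c\big(r_jG_{j,c}-D_t(x,c)\big).$$

We call the expression in parentheses the *score* of $c$ at $x$. The function $f_{j,t}$ is 1-Lipschitz for $D_t$. Write $f_{j,t}(u)=f_{j,t}(u^t)$ and

$$S_t(u,v)=\max_j|f_{j,t}(u)-f_{j,t}(v)|.$$

A time $t$ is *good* if the following hold for every scale $r$.

- **(a)** For every $u$, there is a $j$ with $r_j=r$ for which the best score at $u^t$ exceeds all other scores by more than $3r$.
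- **(b)** Whenever $D_t(u,v)>4\lambda r$, there is a $j$ with $r_j=r$ and $|f_{j,t}(u)-f_{j,t}(v)|\ge r$.

**Lemma 2.1.** *The shifts can be fixed in $[-\lambda,\lambda]$ so that all times are good with probability at least $1-n^{-5}$.*

The proof is in Appendix A. From now on we fix such shifts, so $|f_{j,t}|\le\lambda r_j$. Applying (b) to the scale with $4\lambda r<D_t(u,v)\le8\lambda r$ shows that, at good times,

$$D_t(u,v)/(8\lambda)\le S_t(u,v)\le D_t(u,v).\tag{3}$$

Although the coordinates fluctuate, their total drift is small.

**Lemma 2.2.** *For every index $j$,*

$$\sum_{t\ge2}\sum_u\mathbb E\,\Big|\mathbb E\big[f_{j,t}(u)-f_{j,t-1}(u)\mid\mathcal F_{t-1}\big]\Big|=O(\lambda B).$$

*Proof.* A maximum of martingales is a submartingale. Hence

$$\mathbb E[f_{j,t}(u^t)\mid\mathcal F_{t-1}]\ge f_{j,t-1}(u^t)\ge f_{j,t-1}(u^{t-1})-m_t(u).$$

The inner conditional expectation $z$ in the lemma therefore satisfies $|z|\le z+2m_t(u)$. The expectations of $z$ telescope, so the sum is at most $2\lambda r_jn+2B=O(\lambda B)$. ∎

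### 2.2 Lazy Tracking

For a scale $r$, let $\alpha_r=r/(64\lambda^2)$. The next lemma says that short distances in the sketch remain accurate if we occasionally refresh a few elements.

**Lemma 2.3.** *For each scale $r$, one can choose online a set $A_{r,t}\subseteq U$ of refreshed elements at each time $t\ge2$ such that:*

1. $\mathbb E\sum_t|A_{r,t}|=O(\lambda^{10}B/r)$.
2. *Let $t'<t$ be good times such that neither $u$ nor $v$ is refreshed during $(t',t]$. If $\min\{S_{t'}(u,v),S_t(u,v)\}\le8\lambda\alpha_r$, then $|S_t(u,v)-S_{t'}(u,v)|\le\alpha_r/16$.*

*Proof sketch.* We group the elements into clusters of radius $O(\lambda r)$. Within a cluster, the differences of a coordinate are bounded, and by Lemma 2.2 they have little drift. Such a process rarely changes by $\Omega(\alpha_r)$. The full proof is in Appendix A. ∎

### 2.3 Lazy Smoothing

Updating a coordinate only after it has changed a lot makes it move slowly, but it can separate close elements. We repair this by a sequence of projections, one per scale.

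Let $\mathcal K\subseteq\mathbb R^U$ be a nonempty set defined by constraints $g(u)-g(v)\le\ell(u,v)$ for some ordered pairs $(u,v)$. Let $P$ be the Euclidean projection onto $\mathcal K$. The optimality conditions say that $g'=Pg$ exactly when $g'\in\mathcal K$ and $g-g'$ is the net outflow of a nonnegative flow on the pairs that are tight for $g'$.

**Lemma 2.4.** *For all $g,h\in\mathbb R^U$ and $c\in\mathbb R$,*

$$\sum_u(Pg(u)-Ph(u)-c)_+\le\sum_u(g(u)-h(u)-c)_+.$$

*In particular, $P$ is nonexpansive in $\ell_1$, and $g\le h+c$ implies $Pg\le Ph+c$.*

*Proof.* Let $w=Pg-Ph$ and $A=\{u:w(u)>c\}$. A pair $(u,v)$ that is tight for $Pg$ has $w(u)\ge w(v)$. So the flow for $g$ never enters $A$, and $\sum_A(g-Pg)\ge0$. Symmetrically, $\sum_A(h-Ph)\le0$. Hence $\sum_A(w-c)\le\sum_A(g-h-c)$. ∎

**Lemma 2.5.** *Fix a scale $r$. Let $\alpha=\alpha_r$ and $1\le L\le2-1/\lambda$. Suppose that, before the first time that is not good, we receive online functions $g_t$ with $|g_t(u)-g_t(v)|\le LS_t(u,v)+2\alpha$. Then we can produce online functions $g'_t$ with*

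1. $\|g'_t-g_t\|_\infty\le2\alpha$;
2. $|g'_t(u)-g'_t(v)|\le(L+1/\lambda)S_t(u,v)+\alpha$;
3. $\|g'_t-g'_{t-1}\|_1\le\|g_t-g_{t-1}\|_1+8\alpha|A_{r,t}|$.

The coefficient of $\|g_t-g_{t-1}\|_1$ in part 3 is exactly one. This lets us apply the lemma at logarithmically many scales in a row.

*Proof.* Let $e_t(u,v)=S_{t'}(u,v)$, where $t'\le t$ is the last time at which $u$ or $v$ was refreshed, or $t'=1$ if there is none. Call the pair *near* if $e_t(u,v)\le4\lambda\alpha$. By Lemma 2.3, near pairs have $|e_t-S_t|\le\alpha/16$, and all other pairs have $S_t\ge2\lambda\alpha$.

Put $L'=L+1/\lambda\le2$. Define $g'_t$ as the projection of $g_t$ onto the constraints

$$|g(u)-g(v)|\le L'e_t(u,v)+\tfrac34\alpha\qquad\text{for all near pairs}.$$

*Parts 1 and 2.* The function $g^\circ(u)=\min_v(g_t(v)+LS_t(u,v))$ is $L$-Lipschitz for $S_t$, so it satisfies the constraints. Also $g^\circ\le g_t\le g^\circ+2\alpha$. Lemma 2.4 gives $g^\circ\le g'_t\le g^\circ+2\alpha$, which proves part 1.

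The same inequalities give $|g'_t(u)-g'_t(v)|\le LS_t(u,v)+2\alpha$. This proves part 2 for pairs that are not near. For near pairs, part 2 follows from the constraints.

*Part 3.* No element $u$ has both an incoming tight pair $(v,u)$ and an outgoing tight pair $(u,w)$. Otherwise, with $e=e_t(v,u)+e_t(u,w)$, part 2 would give

$$L'e+\tfrac32\alpha=g'_t(v)-g'_t(w)\le L'\big(e+\tfrac18\alpha\big)+\alpha\le L'e+\tfrac54\alpha.$$

The total flow on the pairs containing $u$ is therefore $|g_t(u)-g'_t(u)|\le2\alpha$.

The constraints on pairs disjoint from $A_{r,t}$ are the same at times $t-1$ and $t$. Let $\mathcal K^\circ$ be the set they define. At each of the two times, delete the flow on all pairs that meet $A_{r,t}$. This exhibits the output as the projection onto $\mathcal K^\circ$ of a function within $\ell_1$ distance $4\alpha|A_{r,t}|$ of the input. Lemma 2.4 completes the proof. ∎

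**Lemma 2.6.** *For every distribution over phases, some online algorithm produces fractional layouts in $\ell_1$ of expected cost $O(\lambda^{12}B)$.*

*Proof.* Fix an index $h$ with $r_h\le n$. Keep a lazy copy $z_t(u)$ of $f_{h,t}(u)$, which is reset to $f_{h,t}(u)$ whenever the two differ by more than $r_h/32$.

Consider the potential $\sum_u(z(u)^2-2z(u)f_{h,t}(u))$, whose absolute value is at most $3n\lambda^2r_h^2$. A reset of size $\Delta$ lowers it by $\Delta^2\ge\Delta r_h/32$. By Lemma 2.2, the changes of $f_{h,t}$ raise it by $O(\lambda^2r_hB)$ in expectation. Hence $\mathbb E\sum_t\|z_t-z_{t-1}\|_1=O(\lambda^2B)$.

Starting from $z_t$ and $L=1$, apply Lemma 2.5 with $\alpha=r_h/32,\ r_h/64,\dots,1$ in turn. If $r_h<32$, there is nothing to apply. There are fewer than $\lambda$ steps, and each value $64\lambda^2\alpha$ is a scale. The final function $g_{h,t}$ satisfies

$$\|g_{h,t}-f_{h,t}\|_\infty\le r_h/4,\qquad|g_{h,t}(u)-g_{h,t}(v)|\le2S_t(u,v)+2\le4D_t(u,v)\quad(u\ne v).$$

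By Lemmas 2.3 and 2.5, its expected total movement in $\ell_1$ is $O(\lambda^9B)$.

Let $p_t(u)=16\lambda\,(g_{h,t}(u))_h$, with the $\ell_1$ norm. For $u\ne v$, apply (b) to the scale with $4\lambda r<D_t(u,v)\le8\lambda r$. Some coordinate $g_{h,t}$ separates $u$ and $v$ by at least $r/2$, so

$$D_t(u,v)\le\|p_t(u)-p_t(v)\|\le O(\lambda^3)D_t(u,v).$$

Thus $p_t$ satisfies (1). Request $t$ is determined by $\mathcal F_t$, so $\mathbb E\sum_tD_t(u_t,v_t)\le B$. The expected access cost is therefore $O(\lambda^3B)$, and the expected movement is $O(\lambda^{12}B)$.

At the first time that is not good, and on histories of probability zero, switch permanently to a fixed true layout, padded with zero coordinates. This costs at most $n^5$ and happens with probability at most $n^{-5}$. ∎

### 2.4 Removing the Distribution

*Proof of Theorem 1.2.* Associate with each online algorithm that produces fractional layouts in some $\ell_1$ space its vector of costs, indexed by the finitely many phases.

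These vectors form a convex set. Given algorithms producing $p_t$ and $p'_t$ and a weight $w\in[0,1]$, use the concatenation $(wp_t,(1-w)p'_t)$. Every distance is then the corresponding convex combination, so (1) is preserved and costs combine linearly.

Let $cB$ be the bound of Lemma 2.6, where $c=O(\lambda^{12})$. Suppose our convex set is disjoint from $\{x:x_\sigma\le2c\operatorname{OPT}(\sigma)\text{ for all }\sigma\}$. The latter set is downward closed, so a separating hyperplane has a nonnegative normal. After normalization, this is a distribution over phases on which every algorithm has expected cost at least $2cB$. That contradicts Lemma 2.6. ∎

## 3 Lazy Rounding onto the Grid

This section proves Theorem 1.3. We work on the torus $\mathbb T=(\mathbb R/N\mathbb Z)^d$ with its Euclidean distance. Its volume is $n$. There are again three steps.

1. We maintain a Lipschitz map to $\mathbb T$ under which the elements have almost uniform density (Section 3.1).
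2. We remove the remaining long-range imbalance by a heat flow (Section 3.2).
3. We match the elements to nearby nodes (Section 3.3).

### 3.1 Equalizing the Density

Let $E$ be the normed space containing the fractional layouts. Set $\beta=\lambda^{-3}$ and $b=\lambda^{2d+22}$. Let $a_i=N/2^{i-1}$, and let $I$ be the last level with $a_I\ge b$. Note that $I\le\lambda$.

**Windows.** Consider a level $i\le I$ and write $a=a_i$. If $4\lambda a>N$, the level has a single *window* $W=\mathbb T$, which forms one class, and we set $\chi_W=1$.

Otherwise, tile $\mathbb T$ by half-open cubes of side $4\lambda a$, and shift the tiling by each vector in $\{0,2\lambda a\}^d$. This gives $2^d$ *classes* of windows. For $x\in W$ let $\chi_W(x)=\min\{1,\operatorname{dist}(x,\partial W)/(\lambda a)\}$, and let $\chi_W=0$ outside $W$. Every $x\in\mathbb T$ has a window with $\chi_W(x)=1$.

**The Map.** Each window stores a function $\theta_W:E\to[0,1]^{2d}$ whose coordinates are $(b/a)$-Lipschitz. Let $\langle s\rangle$ be the distance from $s$ to the nearest integer. Define $\zeta:\mathbb R^{2d}\to[-1,1]^d$ by $\zeta(s)_k=2\langle s_k\rangle-2\langle s_{d+k}\rangle$. Starting from $X_0=0$, define maps $X_i:E\to\mathbb T$ by

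$$X_i(y)=X_{i-1}(y)+a_i\,\zeta\Big(\sum_{W\text{ at level }i}\chi_W(X_{i-1}(y))\,\theta_W(y)\Big).\tag{4}$$

At most $2^d$ terms of the sum are nonzero. Hence $\operatorname{Lip}(X_i)\le(1+O(1/\lambda))\operatorname{Lip}(X_{i-1})+O(b)$, and all the $X_i$ are $L$-Lipschitz with $L=O(\lambda b)$.

If $s$ is uniform modulo $1$, then $\zeta(s)$ has density $\prod_k(1-|x_k|)_+$. Let $K_i$ be the density of $a_i\zeta(s)$ on $\mathbb T$. It is $O(a_i^{-d-1})$-Lipschitz, and $K_1$ is uniform.

**The Error of a Window.** For $y\in E$, let $\kappa_{i,q}(y)$ be the law of the right side of (4) in the following experiment. We keep the vectors $\theta_W(y)$ of the first $q$ classes and replace the others by independent uniform vectors in $[0,1]^{2d}$.

Some window has $\chi_W=1$, so $\kappa_{i,0}(y)$ is the translate of $K_i$ by $X_{i-1}(y)$. For the last class $q$, the law $\kappa_{i,q}(y)$ is the point mass at $X_i(y)$.

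Let $p$ be the current fractional layout. For a window $W$ of level $i$ and class $q$, put

$$\nu_W=\sum_{u:\ X_{i-1}(p(u))\in W}\big(\kappa_{i,q}(p(u))-\kappa_{i,q-1}(p(u))\big).$$

This signed measure has total mass zero and is supported in $W+[-a_i,a_i]^d$. Let $\|\nu_W\|$ be its transportation norm, that is, the supremum of $\int f\,d\nu_W$ over 1-Lipschitz $f$. Call $W$ *fresh* if $\|\nu_W\|\le\beta a_i^{d+1}$, and *valid* if $\|\nu_W\|\le2\beta a_i^{d+1}$.

Let $\mu_i$ be the sum of unit masses at the points $X_i(p(u))$. Telescoping over the classes gives

$$\mu_i=\mu_{i-1}*K_i+\sum_{W\text{ at level }i}\nu_W.\tag{5}$$

**Lemma 3.1.** *If all windows of levels at most $i$ are valid, then $\|\mu_i*K_{i+1}-1\|_\infty\le1/\lambda$. In particular, every ball of radius $a_{i+1}$ has $\mu_i$-measure $O(a_{i+1}^d)$.*

*Proof.* We have $\mu_0*K_1=1$. A valid window of level $j$ satisfies $\|\nu_W*K_{j+1}\|_\infty=O(\beta)$, and only $O(1)$ such functions are nonzero at any point. Convolving (5) with $K_{j+1}$ shows that each level adds $O(\beta)$ to the error. The total is $O(\lambda\beta)\le1/\lambda$.

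The last claim holds because $K_{i+1}=\Omega(a_{i+1}^{-d})$ on the ball of radius $a_{i+1}/2$ around the origin. ∎

**Lemma 3.2.** *Let $W$ be a window of level $i$, and suppose all windows of smaller levels are valid. Whatever the other windows store, some choice of $\theta_W$ makes $W$ fresh.*

This is the only place in the rounding that uses the bound on ball sizes given by (1). The proof is probabilistic and appears in Appendix B. To *rebuild* $W$ is to make such a choice.

A *stage* is a pair (level, class), and stages are ordered lexicographically. The error $\nu_W$ does not depend on later stages or on other windows of its own stage. At time $1$ we build all windows in order of stages. At each later time we run Algorithm 1.

> **Algorithm 1: Lazy Window Rebuilding**
>
> 1. Replace $p_{t-1}$ by $p_t$, keeping all functions $\theta_W$. Set $Z\leftarrow\emptyset$.
> 2. For each stage $(i,q)$ in order:
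>    - Rebuild every window of the stage that meets $Z$ or is not valid.
>    - Add $W+[-2a_i,2a_i]^d$ to $Z$ for every window $W$ just rebuilt.
> 3. Output $x_t(u)=X_I(p_t(u))$.

After each run, all windows are valid.

**Lemma 3.3.** $\sum_t\operatorname{disp}(x_{t-1},x_t)=\tilde O\big(\sum_t\operatorname{disp}(p_{t-1},p_t)\big)$.

*Proof.* Use the potential $\Phi=\sum_W(\|\nu_W\|-\beta a_W^{d+1})_+$, where $a_W=a_i$ for a window of level $i$. It is zero at time $1$.

*Step 1 of the algorithm.* The outputs move by at most $L\operatorname{disp}(p_{t-1},p_t)$.

Fix a stage $(i,q)$ and let $h(y)=\kappa_{i,q}(y)-\kappa_{i,q-1}(y)$. Coupling the uniform vectors shows that $h$ is $2L$-Lipschitz in the transportation norm. It vanishes whenever $X_{i-1}(y)$ lies on the boundary of a window of this stage.

Suppose an element moves from $y$ to $y'$. If it stays in one window of the stage, it changes that window's error by at most $2L\|y-y'\|$. If it changes windows, then $h$ vanishes somewhere on the segment from $y$ to $y'$, so $\|h(y)\|+\|h(y')\|\le2L\|y-y'\|$. There are $O(\lambda)$ stages, so $\Phi$ rises by $O(\lambda L)\operatorname{disp}(p_{t-1},p_t)$.

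*Step 2 of the algorithm.* Call $u$ *touched* once $X_{i-1}(p_t(u))$ lies in a rebuilt window of some level $i$. Until then, none of the functions used to place $u$ has changed.

Suppose $u$ is first touched at level $i$. Its old and new positions at all levels $j\ge i-1$ differ from $X_{i-1}(p_t(u))$ by at most $\sum_{k\ge i}a_k\le2a_i$ in each coordinate. All these positions therefore lie in $Z$ from then on. It follows that a window that does not meet $Z$ at its turn has the same error as it had just after Step 1.

Call a window an *initiator* if it is rebuilt although it does not meet $Z$. Windows that are not rebuilt keep their error, and rebuilt windows become fresh. Hence $\Phi$ drops by at least $\beta a_W^{d+1}$ for each initiator $W$, and no term of $\Phi$ rises.

Every rebuilt window descends from an initiator through a chain of windows of strictly increasing stages, each meeting the enlargement of the previous one. The sizes decrease geometrically, with at most $2^d$ stages per level. So all descendants of an initiator $W$ of level $i$ lie within distance $O(\lambda a_i)$ of $W$.

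Charge each touched element to an initiator of the window that first touches it. By Lemma 3.1, $W$ is charged for $O((\lambda a_i)^d)$ elements, and the output of each changes by $O(a_i)$. The displacement in Step 2 is thus at most $O(\lambda^d/\beta)$ times the drop in $\Phi$. ∎

### 3.2 Flattening

A density within $1\pm1/\lambda$ does not yet allow a matching to nearby nodes, since small excesses can add up over a large region. We correct them by a map with constant Lipschitz constant.

Call $z:U\to\mathbb T$ *balanced* if both of the following hold.

- Every ball of radius $b$ contains $O(b^d)$ elements.
- The unit masses at the points $z(u)$ can be transported to Lebesgue measure so that all but $O(1)$ of the total mass travels distance $O(b)$.

**Lemma 3.4.** *To each $x:U\to\mathbb T$ whose counting measure $\mu$ satisfies $\|\mu*K_{I+1}-1\|_\infty\le1/\lambda$, one can assign a balanced $z:U\to\mathbb T$ such that:*

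1. $\operatorname{dist}(z(u),z(v))=O(\operatorname{dist}(x(u),x(v)))$ *for all $u,v$.*
2. *If $z'$ is assigned to $x'$, then $\operatorname{disp}(z,z')=\tilde O(\operatorname{disp}(x,x'))$.*

*Proof sketch.* Let the density evolve by the heat equation, and let the elements follow the resulting velocity field. Each of the $O(\lambda)$ scales stretches distances by a factor $1+O(1/\lambda)$. The full proof is in Appendix B. ∎

### 3.3 Matching Elements to Nodes

Identify the nodes of the discrete torus $\mathbb Z_N^d$ with the unit cubes of $\mathbb T$.

**Lemma 3.5.** *Given balanced maps $z_1,z_2,\dots$ online, one can maintain bijections from $U$ to $\mathbb Z_N^d$ that place each $u$ within distance $O(\lambda^3b)$ of $z_t(u)$. Their total displacement is $\tilde O\big(n+\sum_t\operatorname{disp}(z_{t-1},z_t)\big)$.*

*Proof sketch.* We cut the torus into cells and maintain an integral flow that carries surplus elements to neighboring cells. We cancel a cycle of this flow only when the drop in a quadratic potential pays for it. The full proof is in Appendix B. ∎

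### 3.4 The Online Algorithm

*Proof of Theorem 1.3.* Apply Algorithm 1, Lemma 3.4 and Lemma 3.5 in turn. Then map $\mathbb Z_N^d$ to the grid by listing each coordinate cycle as $1,3,5,\dots,6,4,2$. This bijection stretches distances by at most a constant. For $u\ne v$,

$$|\pi_t(u)-\pi_t(v)|=O\big(L\|p_t(u)-p_t(v)\|+\lambda^3b\big)=O(\lambda^{2d+25})\,\|p_t(u)-p_t(v)\|,$$

because $\|p_t(u)-p_t(v)\|\ge1/6$. The displacement bound follows from Lemmas 3.3, 3.4 and 3.5. ∎

*Proof of Theorem 1.1.* Cut the input into phases. In each phase, compute $p_t$ by Theorem 1.2 and $\pi_t$ by Theorem 1.3. Serve request $t$ in the previous layout, and then move to $\pi_t$.

For $t\ge2$, this costs at most $|\pi_t(u_t)-\pi_t(v_t)|+3\operatorname{disp}(\pi_{t-1},\pi_t)$. The first step of a phase costs $O(n^2)$. Since $\operatorname{OPT}(\sigma)\ge n^3$, a complete phase $\sigma$ costs $\tilde O(\operatorname{OPT}(\sigma))$.

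The values $\operatorname{OPT}(\sigma)$ of the complete phases sum to at most twice the optimal cost of the whole input. An incomplete last phase costs $O(n^5)$, which goes into the additive term. ∎

**Remark.** A phase is a finite game, so a strategy at least as good as ours can be found by exhaustive search. The algorithm can therefore be made computable, although the proof uses real numbers and a separation argument.

## 4 Concluding Remarks

The competitive ratio of Online Grid Update now lies between $\Omega(\log n)$ and $(\log n)^{O(d^2)}$. The correct exponent remains open, as does the question of whether it must grow with $d$. The correct growth rate in Corollary 1.4 is also open.

A second question is whether a polynomial-time algorithm can be polylogarithmically competitive. The main obstacle in our proof is the minimax step, which ranges over all request sequences of a phase.

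Finally, Section 2 uses little about grids beyond the linear constraints (1). It would be interesting to know which other host networks admit a lazy rounding like that of Theorem 1.3.

## References

- **[ABL+20]** C. Avin, M. Bienkowski, A. Loukas, M. Pacut, S. Schmid. Dynamic balanced graph partitioning. *SIAM J. Discrete Math.*, 2020.
- **[ADS19]** C. Avin, I. van Duijn, S. Schmid. Self-adjusting linear networks. arXiv:1905.02472, 2019.
- **[APSS22]** V. Aksenov, A. Paramonov, I. Salem, S. Schmid. Self-adjusting linear networks with ladder demand graph. arXiv:2207.03948, 2022.
- **[BE24]** M. Bienkowski, G. Even. An improved approximation algorithm for dynamic minimum linear arrangement. *STACS*, 2024.
- **[BK02]** D. Burago, B. Kleiner. Rectifying separated nets. *Geom. Funct. Anal.*, 2002.
- **[Bou85]** J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. *Israel J. Math.*, 1985.
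- **[CT80]** M. Crandall, L. Tartar. Some relations between nonexpansive and order preserving mappings. *Proc. AMS*, 1980.
- **[DKK18]** M. Dymond, V. Kaluža, E. Kopecká. Mapping $n$ grid points onto a square forces an arbitrarily large Lipschitz constant. *Geom. Funct. Anal.*, 2018.
- **[DMPS26]** J. Dallot, D. Melnyk, M. Pacut, S. Schmid. Online graph embedding in star graphs. arXiv:2605.17051, 2026.
- **[DPB+24]** J. Dallot, M. Pacut, M. Bienkowski, D. Melnyk, S. Schmid. Learning minimum linear arrangement of cliques and lines. arXiv:2405.15963, 2024.
- **[Dym20]** M. Dymond. Lipschitz constant $\log n$ almost surely suffices for mapping $n$ grid points onto a cube. Preprint, 2020.
- **[ENRS00]** G. Even, J. Naor, S. Rao, B. Schieber. Divide-and-conquer approximation algorithms via spreading metrics. *J. ACM*, 2000.
- **[Fei00]** U. Feige. Approximating the bandwidth via volume respecting embeddings. *J. Comput. Syst. Sci.*, 2000.
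- **[FKK+20]** D. Fotakis, L. Kavouras, G. Koumoutsos, S. Skoulakis, M. Vardas. The online min-sum set cover problem. *ICALP*, 2020.
- **[IKR81]** A. Itai, A. Konheim, M. Rodeh. A sparse table implementation of priority queues. *ICALP*, 1981.
- **[KM12]** Y.-H. Kim, E. Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. *Math. Ann.*, 2012.
- **[KMPS26]** T. Kesselheim, M. Molinaro, K. Patton, S. Singla. Online algorithms via minimax and posterior matching. arXiv:2608.01616, 2026.
- **[MPX13]** G. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. *SPAA*, 2013.
- **[OPS+18]** N. Olver, K. Pruhs, K. Schewior, R. Sitters, L. Stougie. The itinerant list update problem. *WAOA*, 2018.
- **[SRS18]** A. Schild, S. Rao, N. Srivastava. Localization of electrical flows. *SODA*, 2018.
- **[Vem98]** S. Vempala. Random projection: a new approach to VLSI layout. *FOCS*, 1998.

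## A Deferred Proofs of Section 2

### A.1 Choosing the Shifts

*Proof of Lemma 2.1.* Draw independent standard Gumbel shifts, and let $\mathcal G$ be the event that they all lie in $[-\lambda,\lambda]$. Then $\Pr[\mathcal G]\ge1/2$. Fix a phase, a time $t$ and a scale $r$.

By (2), condition (a) fails for a given element with probability at most $(1-e^{-3})^\lambda$.

For (b), suppose $D_t(u,v)>4\lambda r$. Restrict the maximum defining $f_{j,t}(u)$ to the points within distance $2\lambda r$ of $u^t$, and do the same for $v$. On $\mathcal G$ this changes neither value, since $u^t$ has score at least $-\lambda r$ at itself, and likewise for $v^t$.

The two restricted maxima use disjoint sets of shifts, so they are independent. Each has density at most $1/(er)$, so they differ by less than $r$ with probability at most $2/e$. Hence the probability that $\mathcal G$ holds and (b) fails for $u,v$ is at most $(2/e)^\lambda$.

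Take a union bound over times, scales and elements. For large $C$, the probability that $\mathcal G$ holds and some time is not good is at most $n^{-5}/2$. Averaging over phases gives a choice of shifts in $\mathcal G$ with the required property. ∎

### A.2 Lazy Tracking

*Proof of Lemma 2.3.* Fix a scale $r$ and an index $j$ with $r_j=r$.

**Clusters.** Each element $u$ keeps a point $c(u)$ as its *center*. At time $1$ this is a point of maximum score for $j$. At time $t$, the element keeps its center if that center's score at $u^t$ is at least $f_{j,t}(u)-r$. Otherwise it switches to a point of maximum score.

Let $\gamma_t(u)>r$ be the score gained by a switch, and let $\gamma_t(u)=0$ if there is no switch. A *cluster* is a set of all elements with a given center. We need three facts.

First, the score of the current center lies in $[-(\lambda+1)r,\lambda r]$. Between times $t-1$ and $t$, before any switch, it falls by at most $m_t(u)$ in conditional expectation. Therefore

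$$\mathbb E\sum_{t,u}\gamma_t(u)\le(2\lambda+1)rn+B=O(\lambda B).\tag{6}$$

In particular, the expected number of switches is $O(\lambda B/r)$.

Second, the current center satisfies $D_t(u^t,c(u))\le3\lambda r$. A center $c$ abandoned at time $t$ satisfies $D_t(u^t,c)\le2\lambda r+\gamma_t(u)\le3\lambda\gamma_t(u)$.

Third, suppose that $t$ is good and $D_t(u,v)\le r$. Take the index $j$ given by (a) for $u$. The best point at $u^t$ beats every other point by more than $r$ at both $u^t$ and $v^t$. So $u$ and $v$ are in the same cluster for this index.

**Stored Values.** Fix $j$ and an arbitrary index $h$. Write $f=f_{h,t}$ and $s=\alpha_r/64$. Each element stores a number $y(u)$, initially zero. At each time, after the centers are updated, do the following.

1. Set $y(u)=0$ for every element that has switched.
2. In each cluster, subtract the mean of $y$ from all members.
3. While some cluster contains $u,v$ with $f(u)-y(u)>f(v)-y(v)+2s$, make a *transfer*: add $s$ to $y(u)$ and subtract $s$ from $y(v)$.

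Consider the potential

$$\Psi=\sum_u\Big(y(u)^2-2y(u)\big(f(u)-f(c(u))\big)\Big).$$

It starts at zero, and with the current centers it is at least $-n(3\lambda r)^2$. A transfer lowers it by at least $2s^2$, so step 3 terminates.

After step 3, the values $y$ sum to zero in each cluster, and the values $f-y$ in a cluster differ by at most $2s$. The values $f$ in a cluster differ by at most $6\lambda r$. Hence $|y(u)|\le Y:=7\lambda r$.

The potential can rise in three ways.

- *The function $f$ changes.* The terms $f(c(u))$ cancel, because $y$ sums to zero in each cluster. By Lemma 2.2, the total expected rise is $2Y\cdot O(\lambda B)$.
- *An element $u$ switches.* Its term becomes zero. By the second fact, its term was at least $-6\lambda Y\gamma_t(u)$.
- *The means are subtracted.* A cluster that has lost $k$ members has $|\sum y|\le kY$. Subtracting the mean raises $\Psi$ by at most $2kY\cdot3\lambda r$. This is at most $6\lambda Y\gamma_t(u)$ per departing element $u$.

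Together with (6), these bounds give

$$2s^2\,\mathbb E[\text{number of transfers}]\le9\lambda^2r^2n+O(\lambda^2YB)=O(\lambda^3rB).$$

Since $s=\Theta(r/\lambda^2)$, the expected number of transfers is $O(\lambda^7B/r)$.

**Refreshes.** Put $u$ in $A_{r,t}$ if, for some $j$ with $r_j=r$ and some $h$, it switches or takes part in a transfer at time $t$. There are $O(\lambda^3)$ pairs $(j,h)$, which proves part 1.

For part 2, we have $S(u,v)\le8\lambda\alpha_r=r/(8\lambda)$ at one of the two times. By (3), $D(u,v)\le r$ at that time, so $u$ and $v$ then share a cluster for some $j$. Neither element switches during $(t',t]$, so they share this cluster throughout.

Neither takes part in a transfer, so for each $h$ the difference $y(u)-y(v)$ stays constant. At both times it is within $2s$ of $f_h(u)-f_h(v)$. Each coordinate difference therefore changes by at most $4s=\alpha_r/16$, and so does $S(u,v)$. ∎

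## B Deferred Proofs of Section 3

### B.1 Rebuilding a Window

*Proof of Lemma 3.2.* Let $a=a_i$ and $r=a/b\ge1$. Take independent standard Gumbel variables $G_v$ for $v\in U$, and define on $E$

$$\Gamma(y)=\max_v\Big(G_v-\frac{\|y-p(v)\|}r\Big)-\ln\sum_ve^{-\|y-p(v)\|/r}.$$

The function $\Gamma$ is $(2/r)$-Lipschitz, and each value $\Gamma(y)$ is standard Gumbel. Hence $\exp(-e^{-\Gamma})$ is $(1/r)$-Lipschitz, and each of its values is uniform in $[0,1]$.

Let the $2d$ coordinates of $\theta_W$ be independent copies of this function. For every Borel set $A\subseteq\mathbb T$, the quantity $\nu_W(A)$ is then a sum of centered random variables in $[-1,1]$, one for each element in $W$. The term for $u$ depends only on $\theta_W(p(u))$. By Lemma 3.1, the number of terms is $m=O((\lambda a)^d)$.

With probability at least $1-1/n$, all the Gumbel variables lie in $[-\lambda,\lambda]$. In that case the maximum at $p(u)$ is attained within distance $2\lambda r$ of $p(u)$. If $\|p(u)-p(u')\|>4\lambda r$, the two terms therefore agree, with probability at least $1-1/n$, with two independent bounded variables. Their covariance is $O(1/n)$.

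By (1), each $u$ has $O((\lambda r)^d)$ elements within distance $4\lambda r$. It follows that

$$\mathbb E|\nu_W(A)|\le\sqrt{\operatorname{Var}\nu_W(A)}=O\big(\sqrt{m(\lambda r)^d}\big)=O(\lambda^da^db^{-d/2}).$$

The support of $\nu_W$ lies in a fixed set of diameter $O(\lambda a)$. Partition this set into $O(\lambda^{d(d+5)})$ boxes of side at most $a\lambda^{-d-4}$. Move the mass in each box to a single point of the box, and then cancel the remaining masses. This gives

$$\|\nu_W\|\le O(ma\lambda^{-d-4})+O(\lambda a)\sum_{\text{boxes }A}|\nu_W(A)|.$$

Since $b^{d/2}=\lambda^{d^2+11d}$,

$$\mathbb E\|\nu_W\|=O\big(\lambda^{-4}+\lambda^{d^2+6d+1}b^{-d/2}\big)a^{d+1}=O(\lambda^{-4})\,a^{d+1}\le\beta a^{d+1}.$$

Some outcome therefore makes $W$ fresh. ∎

### B.2 Flattening

*Proof of Lemma 3.4.* Let $H_s$ be the heat kernel on $\mathbb T$, that is, the periodization of the Gaussian density of variance $2s$ in each coordinate. For $1\le s\le s^*:=\lambda N^2$, put

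$$\rho_s=\mu*K_{I+1}*H_s,\qquad V_s=-\nabla\rho_s/\rho_s.$$

Let $F_s$ be the flow of the velocity field $V_s$, with $F_1$ the identity. The heat equation reads $\partial_s\rho_s+\operatorname{div}(\rho_sV_s)=0$, so $F_s$ pushes $\rho_1$ forward to $\rho_s$. Define $z(u)=F_{s^*}(x(u))$.

**Part 1.** We have $|\rho_s-1|\le1/\lambda$. For $k=1,2$, the bound $\|\nabla^kH_s\|_{L^1}=O(s^{-k/2})$ gives $|\nabla^k\rho_s|=O(s^{-k/2}/\lambda)$. Hence $|\nabla V_s|=O(1/(\lambda s))$, and

$$\int_1^{s^*}\|\nabla V_s\|_\infty\,ds=O(1).$$

By Grönwall's inequality, every $F_s$ and its inverse are $O(1)$-Lipschitz. This proves part 1.

**Balance.** Since $b/2\le a_{I+1}<b$, the hypothesis implies that every ball of radius $b$ contains $O(b^d)$ of the points $x(u)$. The same then holds for the points $F_s(x(u))$, for every $s$.

Let $\xi$ have density $K_{I+1}*H_1$. Transport the unit mass at $z(u)$ to the law of $F_{s^*}(x(u)+\xi)$. The resulting density is $\rho_{s^*}$. The vector $\xi$ has length $O(b)$ except with probability $1/n$, so all but one unit of the total mass travels distance $O(b)$.

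Every nonconstant Fourier mode decays at rate at least $4\pi^2/N^2$. Thus $\|\rho_{s^*}-1\|_{L^1}\le ne^{-\lambda}\le1$. Moving at most one more unit of mass yields Lebesgue measure, so $z$ is balanced.

**Part 2.** Let primes denote the objects defined from $x'$. Put $\Delta=\operatorname{disp}(x,x')$ and $y_u(s)=F_s(x(u))$. Grönwall's inequality gives

$$\operatorname{disp}(z,z')\le O(1)\Big(\Delta+\int_1^{s^*}\sum_u|V_s-V'_s|(y_u(s))\,ds\Big).\tag{7}$$

Pointwise,

$$|V_s-V'_s|\le2|\nabla(\rho_s-\rho'_s)|+O(s^{-1/2})\,|\rho_s-\rho'_s|.$$

Every unit ball contains $O(b^d)$ of the points $y_u(s)$. Lift these points periodically to $\mathbb R^d$ and sum the derivatives of the Gaussian over them. For $s\ge1$ and $k=1,2$, this gives

$$\sup_{y\in\mathbb T}\sum_u|\nabla^kH_s(y_u(s)-y)|=O(b^ds^{-k/2}).$$

The same bound holds for $K_{I+1}*H_s$, which is an average of translates of $H_s$. The function $\rho_s-\rho'_s$ is a sum of differences between translates of this kernel, and the translation lengths sum to $\Delta$. Hence, for $k=0,1$,

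$$\sum_u|\nabla^k(\rho_s-\rho'_s)(y_u(s))|=O\big(b^d\Delta\,s^{-(k+1)/2}\big).$$

The integrand in (7) is therefore $O(b^d\Delta/s)$, and $\operatorname{disp}(z,z')=O(\lambda b^d\Delta)$. ∎

### B.3 Matching Elements to Nodes

We use the following theorem of Schild, Rao and Srivastava [SRS18]. Take an unweighted graph with at most $n$ vertices, and let $\Pi$ be the orthogonal projection of edge flows onto gradients of vertex potentials. Then the matrix of absolute values of the entries of $\Pi$ has spectral norm $O(\log^2n)$.

In an edge-transitive graph, all row and column sums of that matrix are equal, and so they equal its spectral norm. There, $\Pi$ has norm $O(\lambda^2)$ on both $\ell_1$ and $\ell_\infty$. We also use that $\Pi\phi$ has the same divergence as $\phi$ and depends only on that divergence.

*Proof of Lemma 3.5.* Let $\ell=\lambda^3b$ and $M=\lfloor\ell^d/(8d)\rfloor$. Cut the coordinate circle into arcs of integer length between $\ell$ and $2\ell$. Products of arcs are called *cells*. Cells that share a face are adjacent, and the resulting *cell graph* is a discrete torus, hence edge-transitive.

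**Homes.** Keep a lazy copy $\tilde z_t(u)$ of $z_t(u)$, which is reset whenever their distance exceeds $1$. Let $k_t=\operatorname{disp}(\tilde z_{t-1},\tilde z_t)$. There are at most $k_t$ resets at time $t$, and $\sum_tk_t\le\sum_t\operatorname{disp}(z_{t-1},z_t)$.

The *home* of $u$ is the cell containing $\tilde z_t(u)$. For a cell $C$, let $e_t(C)$ be the number of elements with home $C$, minus the volume of $C$.

There is a real flow $\phi_t$ on the cell graph with divergence $e_t$ and $\|\phi_t\|_\infty=O(b\ell^{d-1})$. To obtain it, take the transport given by balance, started from the points $\tilde z_t(u)$, and route it one coordinate at a time. A path of length $O(b)$ crosses a face only if it starts within distance $O(b)$ of that face. Only $O(b\ell^{d-1})$ elements start there. The longer paths carry $O(1)$ mass in total.

**An Integral Flow.** We maintain an integral flow $\psi$ with divergence $e_t$, viewed as an antisymmetric function on directed edges. While some directed cycle has average $\psi$-value at least $1$, subtract one unit of flow along it. This lowers $\|\psi\|_2^2$ by at least the length of the cycle.

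When no such cycle remains, the edge lengths $1-\psi$ have no negative cycle. Shortest-path potentials then give a gradient $\nabla h$ with $\|\psi-\nabla h\|_\infty\le1$. Therefore

$$\psi=\Pi\phi_t+(\mathrm{Id}-\Pi)(\psi-\nabla h),\qquad\|\psi\|_\infty=O(\lambda^2b\ell^{d-1})=O(\ell^d/\lambda)\le M.$$

At time $1$, start from any integral flow with divergence $e_1$ and cancel cycles. Afterwards $\|\psi\|_2^2=\tilde O(n)$.

At a later time $t$, send one unit from the new home to the old home of each reset element, along a shortest path. This gives a flow $g$ with divergence $e_t-e_{t-1}$ and $\|g\|_1=O(k_t)$. The flow $\Pi g=\Pi(\phi_t-\phi_{t-1})$ has the same divergence. Its $\ell_1$ norm is $O(\lambda^2k_t)$, and its $\ell_\infty$ norm is at most $M$.

By integrality of minimum-cost flows, some integral flow has the same divergence and satisfies the same two bounds. Add it to $\psi$, which raises $\|\psi\|_2^2$ by $O(M\lambda^2k_t)$, and then cancel cycles. The total $\ell_1$ change of $\psi$ after time $1$ is thus $\tilde O(n+\sum_tk_t)$.

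**Placing the Elements.** For each directed edge $(C,C')$ with $\psi(C,C')>0$, select $\psi(C,C')$ elements with home $C$ and let $C'$ *host* them. The selected sets are disjoint. Every other element is hosted by its home.

Such a selection can always be completed greedily, because $C$ is the home of at least $\ell^d-2dM\ge2dM$ elements. Since $\psi$ has divergence $e_t$, every cell hosts exactly as many elements as it has nodes. We place them on these nodes arbitrarily, so each $u$ is within distance $O(\ell)$ of $z_t(u)$.

To update the selection, remove the elements whose home has changed, trim the sets that are too large, and fill those that are too small. The number of elements whose host changes is $O(k_t)$ plus a constant times the $\ell_1$ change of $\psi$.

Elements that keep their host keep their node. The others take the vacated nodes of their new hosts. Each of them moves by $O(\ell)$ plus the distance moved by its lazy copy. The total displacement is therefore $\tilde O(n+\sum_tk_t)$. ∎
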